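\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Breathers without standing waves for the nonlinear Klein-Gordon equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonlinear Klein-Gordon equation with nonnegative nonlinear potential
energy has no standing waves, and it is an open problem whether all its
solutions scatter. We show that in two space dimensions the answer is
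no, even for a single real field. Any defocusing power potential can be
increased by a smooth function, arbitrarily small in $C^1$, so that the
equation acquires an exponentially localized, time periodic solution.
The proof treats the nonlinearity as an unknown and determines it from
an equation of Abel type.
\end{abstract}

\section{Introduction}

This paper is about finite energy solutions of
\begin{equation}
u_{tt}-\Delta u+u+F'(|u|)\frac{u}{|u|}=0,\qquad u:\R\times\R^N\to\C,
\tag{NKG}\label{eq}
\end{equation}
which do not disperse. Here $F$ is smooth and even, with
$F(0)=F''(0)=0$. A \emph{standing wave} is a nonzero finite energy
solution of the form $v(x)e^{-i\omega t}$. A \emph{breather} is a real
finite energy solution which is periodic and not constant in time. A
solution \emph{scatters} if, as $t\to\infty$, it approaches a solution
of the linear equation in the energy norm.

What is known depends on the quotient $Q(s)=F(s)/s^2$, $s>0$. There are
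three cases.
\begin{itemize}
\item (i) $Q$ is nondecreasing. Morawetz estimates are available and,
under suitable growth and nondegeneracy conditions, every solution
scatters. This is due to Brenner \cite{brenner} and Ginibre and Velo
\cite{gv} for $N\ge3$, and to Nakanishi \cite{nak99,nak01} for $N=1,2$.

\item (ii) $Q$ takes a negative value. Then there are data whose energy
is smaller than their charge, and under growth conditions standing
waves exist \cite{bl,bgk,coleman}.

\item (iii) $Q$ is nonnegative but not monotone. The energy always
exceeds the charge and there are no standing waves, but the Morawetz
estimates fail.
\end{itemize}
Whether scattering holds in case (iii) is the question left by
\cite{nak01}; it is stated as an open problem in
\cite[Section 5]{miao}. Soliton resolution would give a positive
answer, since there are no solitons.

A breather would give a negative answer, but breathers are rare. The
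sine-Gordon breather does not persist under general analytic
perturbations \cite{bmw,denzler}, and on the line generic odd analytic
nonlinearities have no small breathers \cite{ggsz}. Breathers do exist
in periodic media \cite{bcls}. For $N\ge2$, Scheider \cite{scheider} and
Mandel and Scheider \cite{ms} found periodic solutions which are only
weakly localized, and the existence of strongly localized ones is left
open in \cite{ms}.

Our purpose is to construct breathers in case (iii) when $N=2$. We start
from any function $F_0$ such that
\begin{equation}
F_0\in C^\infty(\R)\ \text{is even},\qquad F_0(s)=O(s^4)\ \text{as }s\to0,
\tag{$H_0$}\label{H0}
\end{equation}
\begin{equation}
F_0\ge0. \tag{$H_1$}\label{H1}
\end{equation}

\begin{theorem}\label{main}
Let $N=2$, assume (\ref{H0}) and (\ref{H1}), and let $\eta>0$. There is
an even function $F_1\in C_c^\infty((-\eta,\eta)\setminus\{0\})$, with
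$F_1\ge0$ and $\|F_1\|_{C^1}<\eta$, such that (\ref{eq}) with
$F=F_0+F_1$ has a smooth, radial, exponentially decaying breather.
\end{theorem}

\begin{rem}
One may take $F_0=s^6/6$. The unperturbed equation then scatters
\cite{nak99}, while $F$ is strictly positive for $s\ne0$ and equals
$F_0$ near zero and near infinity. Since the breather is real, the
theorem applies both to real fields and to complex fields with gauge
invariance. The proof uses the logarithmic growth of the Green function
of the plane. It says nothing about $N\ge3$, or about the analogous
question for the Schr\"odinger equation.
\end{rem}

\section{Statement of the main results}

From now on $N=2$. We first take $F_0=0$. The breather is then a free
wave, locally close to $\cos t$, except that twice in each period it
grazes a narrow interval of values on which $F\neq0$. We prescribe the
free wave and look for the nonlinearity which makes it periodic.
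Recovering a nonlinearity from overdetermined data is a familiar idea in
inverse problems \cite{cd}. The additional difficulty here is to obtain
$F\ge0$.

\subsection{The free wave}

We write $r=|x|$ and identify radial functions with functions of $r$.
Let $\Lambda=\sqrt{1-\Delta}$ and $E(t)=\Lambda^{-1}\sin(t\Lambda)$. For
$t>0$, $E(t)$ is the convolution with
\begin{equation}\label{kernel}
E(t,x)=\frac{\cos\sqrt{t^2-r^2}}{2\pi\sqrt{t^2-r^2}}\,1_{\{r<t\}} .
\end{equation}
Thus $E(t)$ and $\cos(t\Lambda)$ act on all distributions. The symbols
$J_0,J_1,I_0,K_0$ denote Bessel functions. The sign of $F$ will come
from the following lemma.

\begin{lemma}\label{profile}
There are $\rho\in(3,3.1)$ and a smooth radial function $\varphi$ with
the following properties, where $\sigma=-\Delta\varphi$,
$y=E(\frac\pi2)\varphi$, $k=\cos(\frac\pi2\Lambda)\varphi$ and
$P_0=\rho+\frac\pi2$.
\begin{itemize}
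\item[(a)] $\varphi=-\log r$ for $r\ge\rho$, and $\sigma\le0$ near
$r=\rho$. Moreover $y=-\log r$ and $k=0$ for $r\ge P_0$.
\item[(b)] $y'(r)<0$ for $r>0$, and $y''(0)<0$.
\item[(c)] For $0\le p<P_0$,
\[
H(p):=\int_p^{P_0}\frac{k(r)\,|y'(r)|}{\sqrt{y(p)-y(r)}}\,dr>0 .
\]
\end{itemize}
\end{lemma}

Let $\eps$ be a small parameter and $\gamma_E$ Euler's constant. Set
\[
\kappa=2e^{-\gamma_E-1/\eps^2},\quad \omega=\sqrt{1-\kappa^2},\quad
T=\frac{\pi}{2\omega},\quad
\psi=\frac{\eps^2}{2\pi}K_0(\kappa|\cdot|)*\sigma .
\]
Then $(\kappa^2-\Delta)\psi=\eps^2\sigma$. We have $\int\sigma=2\pi$, and
for $r\ge\rho$ the function $\psi$ is a positive multiple of
$K_0(\kappa r)$. The difference
$K_0(\kappa r)-(\eps^{-2}-\log r)I_0(\kappa r)$ is an entire function of
$\kappa^2r^2$ vanishing at $0$, and $\kappa$ vanishes to infinite order
at $\eps=0$. Therefore $\psi=1+\eps^2\varphi^\eps$, where $\varphi^\eps$
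is smooth in $(\eps,x)$ across $\eps=0$ and $\varphi^0=\varphi$.

Let $v$ be the solution of the linear equation which has the same Cauchy
data as $\psi\cos\omega t$ at $t=T$:
\begin{equation}\label{free}
v(t)=\omega E(T-t)\psi
=\psi\cos\omega t-\eps^2\int_t^TE(s-t)\sigma\,\cos\omega s\,ds .
\end{equation}
Then $v(0)=1+\eps^2y^\eps$ and $v_t(0)=-\eps^2k^\eps$, where
\begin{equation}\label{keps}
k^\eps=-\int_0^T\cos(s\Lambda)\sigma\,\cos\omega s\,ds
=-\omega\int_0^TE(s)\sigma\,\sin\omega s\,ds .
\end{equation}
The functions $y^\eps,k^\eps$ are smooth in $(\eps,x)$, and $y^0=y$,
$k^0=k$. In the variable $\tau=t/\eps$, the part of $v$ which is even in
$t$ equals $1+\eps^2V^\eps$, with
\[
V^\eps=\frac{\cos\eps\tau-1}{\eps^2}+\cos(\eps\tau\Lambda)y^\eps,
\qquad V^0=y(r)-\frac{\tau^2}2 .
\]
By (\ref{free}) there is a constant $C_0$ such that
\begin{equation}\label{vbound}
|v|\le\cos\omega t+C_0\eps^2\qquad\text{for }r\le6,\ 0\le t\le T .
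\end{equation}
We fix $a\ge8$ so large that $C_0-a^2/4\le-\log6$ and that
$\{V^0\ge2y(7)-y(0)\}$ lies in $\{|\tau|<a,\ r<a\}$. Let $D$ be the
closed ball of radius $2a$ in the variables $(\tau,x)$.

\subsection{The nonlinearity as an unknown}

A function of $(\tau,x)$ is called \emph{symmetric} if it is even in
$\tau$ and radial in $x$. For a symmetric $S$ supported in $D$ put
\[
\cG S(\tau)=-\frac1{2\eps}\int E(\eps|\tau-\tau'|)S(\tau')\,d\tau',
\qquad
\cR S=\frac12R\int\cos(\eps\tau\Lambda)S(\tau)\,d\tau .
\]
Here $Rh(p)=\int h(p,x_2)\,dx_2$ is the Radon transform, which is
injective on radial functions with compact support. Both operators
extend smoothly to $\eps=0$. The function
\begin{equation}\label{ansatz}
u(t,x)=1+\eps^2U(t/\eps,x),\qquad U=V^\eps+\eps\,\cG S,
\end{equation}
is even in $t$ and satisfies
\begin{equation}\label{forced}
u_{tt}-\Delta u+u=-\eps S(t/\eps,x).
\end{equation}
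For $\tau$ beyond the support of $S$, evenness gives
$\cG S=-\frac1{2\eps}E(\eps\tau)\int\cos(\eps\tau'\Lambda)S\,d\tau'$.
Hence
\begin{equation}\label{match}
\cR S=Rk^\eps\quad\Longrightarrow\quad u=v\ \text{ at all times after the support of }S .
\end{equation}

We want $S$ to be a function of $U$. It is convenient to label the
values of $U$ by the null planes tangent to its level sets. Let $X$ be
the space of smooth symmetric functions on $D$. Let $P=5$, and let $Y$
be the space of smooth even functions on $\R$ supported in $[-P,P]$.
Since $\rho+T<P$, we have $Rk^\eps\in Y$. For $U\in X$ and $|p|\le6$ put
\[
\Pi_p=\{x_1=p+\eps\tau\},\qquad M(p)=\max_{D\cap\Pi_p}U .
\]
We use the language of tame maps from \cite{ham}. The spaces $X$ and $Y$
are tame, being direct summands of the spaces in
\cite[Section II.1.3]{ham}.

\begin{lemma}\label{chart}
For $(\eps,U)$ near $(0,V^0)$ in $\R\times X$, there are an odd
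increasing diffeomorphism $\mu$ defined on $[-6,6]$, and coordinates
$Z=(\mu(x_1-\eps\tau),\zeta)\in\R\times\R^2$ on a fixed neighbourhood of
$\{U\ge M(P)\}$, such that
\[
M(p)=M(0)-\mu(p)^2,\qquad U=M(0)-|Z|^2 .
\]
The maps $M,\mu,Z$ and the inverses of $\mu,Z$ are smooth tame functions
of $(\eps,U)$. Moreover
\begin{equation}\label{cone}
\{U\ge M(p)\}\subset\{r+|\eps\tau|\le p\}\qquad\text{for }0\le p\le P .
\end{equation}
\end{lemma}

Given $\gamma\in Y$, define $g$ on $(-\infty,M(0)]$ by
$g(M(p))=\gamma(p)$, with $g=0$ below $M(P)$. Set
\[
\cS\gamma=g(U)=\Gamma(|Z|),\qquad \Gamma=\gamma\circ\mu^{-1},\qquad
G(s)=\int_{-\infty}^sg .
\]
A smooth even function is a smooth function of the square of its
argument \cite{whitney}. Hence $g$ is smooth up to $M(0)$, and
$\cS\gamma\in X$. By (\ref{cone}) and finite speed of propagation,
$\cR\cS\gamma\in Y$.

\subsection{Results}

\begin{lemma}\label{solve}
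For small $\eps$ there is $(w,\gamma)\in X\times Y$, depending smoothly
on $\eps$, such that, with $U=V^\eps+\eps w$ and $S=\cS\gamma$,
\begin{equation}\label{system}
w=\cG S\ \text{ on }D,\qquad \cR S=Rk^\eps .
\end{equation}
\end{lemma}

\begin{lemma}\label{sign}
For small $\eps$, the solution of Lemma \ref{solve} satisfies $G\ge0$
and $G(M(0))>0$.
\end{lemma}

These lemmas settle the case $F_0=0$, in a more precise form.

\begin{theorem}\label{thm-free}
For every small $\eps>0$ there is an even $F\in C_c^\infty(\R)$ with
\[
F\ge0,\qquad |F'|\le C\eps,\qquad
\operatorname{supp}F\subset\{s:\ \bigl||s|-1\bigr|\le C\eps^2\},
\]
such that (\ref{eq}) has a smooth radial breather of period
$2\pi/\omega$. For $r\ge6$ it is a positive multiple of
$K_0(\kappa r)\cos\omega t$.
\end{theorem}

Theorem \ref{main} follows by scaling the amplitude and treating $F_0$
as a perturbation. It has the following consequence.

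\begin{cor}\label{cor}
The equation of Theorem \ref{main} has no bounded standing wave, and for
all nonzero data the energy is larger than the modulus of the charge.
Nevertheless it has a solution which does not scatter.
\end{cor}

When $F_0'$ has polynomial growth, every standing wave is bounded by
elliptic regularity.

\section{Proofs}

\noindent\textbf{Proof of Lemma \ref{profile}.} In this proof $T=\pi/2$.
We combine three radial functions $\varphi_j$, and write
$y_j=E(T)\varphi_j$ and $k_j=\cos(T\Lambda)\varphi_j$. The identity
$\int_0^T\lambda^{-1}\sin(s\lambda)\sin s\,ds=\cos(T\lambda)/(1-\lambda^2)$
gives
\begin{equation}\label{m}
\cos(T\Lambda)\phi=m*\Delta\phi,\qquad m=\int_0^TE(s,\cdot)\sin s\,ds .
\end{equation}
By (\ref{kernel}), $m$ is bounded, positive for $r<T$ and zero for
$r>T$.

\medskip
\noindent\emph{Step I.} Let $\varphi_0=-\log r$. Then $k_0=-2\pi m$ and
$-\Delta y_0=2\pi E(T,\cdot)\ge0$. So $y_0$ is smooth for $r<T$, and
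\[
y_0'(r)=-\frac1r\Bigl(1-\sin\sqrt{(T^2-r^2)_+}\Bigr)<0\qquad(r>0).
\]

\noindent\emph{Step II.} Let $\chi$ be smooth, convex and nonincreasing
on $[0,\infty)$, affine near $0$, positive exactly on $[0,3)$, with
$\chi(0)=1$ and $\chi=0$ on $[3,\infty)$. Put $\varphi_1=\chi(r)/r$. Then
\[
\Delta\varphi_1=\frac{\chi''}r-\frac{\chi'}{r^2}+\frac{\chi}{r^3}>0
\qquad(0<r<3).
\]
By (\ref{m}), $k_1>0$ on $(T,T+3)$ and $k_1=0$ for $r\ge T+3$. The
functions $y_1,k_1$ are smooth for $r<T$, because $\varphi_1$ is singular
only at the origin and (\ref{kernel}) is smooth inside the cone.

Set
\[
y_*=\arcsin\min(1,T/r),\qquad k_*=(r^2-T^2)^{-1/2}\,1_{\{r>T\}} .
\]
We claim that
\begin{equation}\label{sing}
y_1-y_*\in C^1(0,\infty),\qquad k_1-k_*\in C^0(0,\infty).
\end{equation}
Since $\varphi_1-1/r$ is smooth, we may replace $\varphi_1$ by $1/r$. A
radial Fourier multiplier $d$ sends $1/r$ to
$\int_0^\infty J_0(r\xi)d(\xi)\,d\xi$. The choices $d=\sin(T\xi)/\xi$
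and $d=\cos(T\xi)$ give $y_*$ and $k_*$. Replacing $\xi$ by
$\sqrt{1+\xi^2}$ changes these multipliers by $O((1+\xi)^{-2})$ and
$O((1+\xi)^{-1})$ respectively. The claim follows from
$|J_0(s)|+|J_0'(s)|\le Cs^{-1/2}$. In particular $k_1$ has a positive
lower bound on $(T,2T+1]$, since $2T+1<T+3$.

\medskip
\noindent\emph{Step III.} Let $\chi_2$ be a radial cutoff equal to $1$
for $r\le T+\frac12$ and to $0$ for $r\ge T+1$. Put
$\varphi_2=\lambda^{-1/2}\chi_2J_0(\lambda r)$, with
$\sqrt{1+\lambda^2}\in1+4\mathbb N$. As $\lambda\to\infty$,
\[
\sup|k_2|\le C\|\widehat{\varphi_2}\|_{L^1}\to0,\qquad
\Delta y_2(0)=-\frac{\lambda^{3/2}}{\sqrt{1+\lambda^2}}\to-\infty .
\]
Also $k_2=0$ for $r\ge2T+1$. We fix $\lambda$ and $r_0\in(0,T/4)$ so that
$k_1+k_2>0$ on $(T,T+3)$ and $\Delta(y_1+y_2)<0$ for $r\le2r_0$.

\medskip
\noindent\emph{Step IV.} Let
$\tilde\varphi=\varphi_0+h(\varphi_1+\varphi_2)$, and let
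$\tilde y,\tilde k$ be the corresponding functions. By Step I and
(\ref{sing}) we can fix $h>0$ so small that $\tilde y-hy_*$ has a
continuous negative derivative on $[r_0/2,7]$. The function $\tilde k$
is bounded below, positive on $(T,T+3)$, and zero beyond.

Let $\varphi$ be the convolution of $\tilde\varphi$ with a radially
nonincreasing mollifier which is positive exactly for $r<\delta$, and
let $\rho=3+\delta$. Then $y$ and $k$ are the mollifications of
$\tilde y$ and $\tilde k$. For small $\delta$, (a) follows from the mean
value property and finite speed of propagation.

We have $\Delta y<0$ for $r\le r_0$. On $[r_0,6]$ the mollification of
$y_*$ is nonincreasing, and for small $\delta$ that of $\tilde y-hy_*$
has negative derivative. This proves (b).

Next, $k>0$ on $[T+\delta,P_0)$, which gives (c) for $p\ge T+\delta$.
We also have $k\ge-C$ and $y(0)-y(P_0)\le C$, uniformly in $\delta$.
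Hence for $p<T+\delta$
\[
H(p)\ge c\int_{T+\delta}^{P_0}k\,|y'|\,dr-C ,
\]
with $c>0$ and $C$ independent of $p$ and $\delta$. By (\ref{sing}),
$\tilde k|\tilde y'|\ge c/(r-T)$ to the right of $T$. By Fatou's lemma
the last integral tends to infinity as $\delta\to0$, and (c) follows.
\qed

\bigskip
\noindent\textbf{Proof of Lemma \ref{chart}.} By Lemma \ref{profile},
$y$ is a smooth function of $r^2$ with negative derivative, and it tends
to $-\infty$. Therefore
\[
z_1=\operatorname{sgn}p\,\sqrt{y(0)-y(|p|)},\quad z_2=\frac\tau{\sqrt2},\quad
z_3=\operatorname{sgn}x_2\,\sqrt{y(|p|)-y(|(p,x_2)|)}
\]
are global smooth coordinates on the space of $(\tau,p,x_2)$. Consider
the cylinder $|z_1|,|z'|\le\sqrt{y(0)-y(7)}$, where $z'=(z_2,z_3)$. On
it the function $\tilde U=U(\tau,p+\eps\tau,x_2)$ is close to
$y(0)-|z|^2$. At the remaining points of $D$ we have $U<y(6.5)$.

For each $z_1$, $\tilde U$ has a unique maximum point $z_*'$, given by
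the implicit function theorem. Taylor's formula gives
$\tilde U=M(p)-|\zeta|^2$, where
\[
\zeta=B^{1/2}(z'-z_*'),\qquad
B=-\int_0^1(1-\theta)\,D^2_{z'}\tilde U\bigl(z_1,z_*'+\theta(z'-z_*')\bigr)\,d\theta ,
\]
and $B$ is close to the identity. The reflection
$(\tau,x_1)\mapsto(-\tau,-x_1)$ preserves $U$ and exchanges $\Pi_{\pm p}$.
So $M$ is even, and it is close to $y(|p|)$. We set
$\mu(p)=p\sqrt{(M(0)-M(p))/p^2}$. Then $Z$ is close to $z$, hence a
coordinate system. We have used only differentiation, integration,
composition and inversion of diffeomorphisms, which are smooth tame
operations \cite[Section II.2]{ham}.

Finally, suppose $U(\tau,x)\ge M(p)$ with $0\le p\le P$. Then
$p'=r+|\eps\tau|<6$. A rotation in $x$, and possibly a change of sign of
$\tau$, move the point to $\Pi_{p'}$. Thus $M(p')\ge M(p)$, that is
$p'\le p$. \qed

\subsection{Proof of Lemma \ref{solve}}\label{sec-nm}

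We use the Nash-Moser theorem in the following form
\cite[Theorems II.3.1.1 and III.1.1.1]{ham}. \emph{Let $\cP$ be a smooth
tame map from an open subset of a tame space to a tame space. If its
derivative is everywhere invertible, and the inverses form a continuous
tame family, then $\cP$ has smooth local inverses.}

Write $\|\cdot\|_s$ for the $H^s$ norm. Let $N_s$ be $1$ plus the
$C^{s+n}$ norm of $(w,\gamma)$, where $n$ is a fixed large integer. A
linear operator $L$ depending on $(\eps,w,\gamma)$ has \emph{order} $d$
if
\[
\|Lh\|_s\le C_s\bigl(\|h\|_{s+d}+N_s\|h\|_{\max(d,0)}\bigr)
\qquad\text{for }s\ge0,\ s+d\ge0 ,
\]
uniformly for small $\eps$ and bounded $N_4$. By the usual product and
composition inequalities, multiplication by a smooth tame coefficient
has order $0$, and so do the changes of variables of Lemma \ref{chart}.

\medskip
\noindent\emph{Step I. The linear operators.} Let $\cR^0$ be obtained
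from $\cR$ by replacing $\Lambda$ with $\sqrt{-\Delta}$. By
d'Alembert's formula and evenness in $\tau$,
\[
\cR^0S(p)=\frac12\iint S(\tau,p+\eps\tau,x_2)\,d\tau\,dx_2 .
\]
For symmetric $S$ supported in $D$, and uniformly in $\eps$,
\begin{equation}\label{lin}
\begin{gathered}
\|\cG S\|_{H^s(D)}+|\eps|\,\|\cG S\|_{H^{s+1}(D)}\le C_s\|S\|_s,\\
\|\cR^0S\|_{s+1/2}\le C_s\|S\|_s,\qquad
\|(\cR-\cR^0)S\|_{s+3/2}\le C_s|\eps|\,\|S\|_s .
\end{gathered}
\end{equation}
For $s=0$ the first line follows from Plancherel's theorem in $x$, and
it extends to all $s$ because $\cG$ commutes with derivatives. For the
second line, $\widehat{Rh}(\xi)=\hat h(\xi,0)$, so $R$ gains half a
derivative on radial functions with fixed compact support. Moreover
$|\cos(t\sqrt{1+\xi^2})-\cos(t\xi)|\le|t|/\sqrt{1+\xi^2}$.

\medskip
\noindent\emph{Step II. The operator $\cA=\cR^0\cS$ is a bijection of
$Y$, and $\cS\cA^{-1}$ has order $1$.} In the variable $\mu=\mu(p)$,
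\begin{equation}\label{abel}
\cA\gamma=A_j\Gamma(\mu):=\int_{\R^2}\Gamma\bigl(\sqrt{\mu^2+|\zeta|^2}\bigr)\,j(\mu,\zeta)\,d\zeta .
\end{equation}
Here $2j$ is the average, over rotations of $\zeta$, of the Jacobian
$d\tau\,dx_2/d\zeta$ on $\Pi_p$. It is smooth tame and bounded away from
zero. It is even in $\mu$, because its integrals over discs are the areas
of the superlevel sets of $U$ in $\Pi_p$.

Put $\vartheta(\mu)=\mu\Gamma(\mu)$, an odd function. The Fourier
transform of radial functions in $\R^3$ gives
\begin{equation}\label{radial}
\|\Gamma(|\cdot|)\|_{H^s(\R^3)}=\sqrt{2\pi}\,\|\vartheta\|_{H^s(\R)} .
\end{equation}
For any smooth $j$ which is radial in $\zeta$, polar coordinates and an
integration by parts in $|\zeta|$ give
\begin{gather}
|A_j\Gamma(\mu)|\le2\pi\sup|j|\int_{|\mu|}^\infty|\vartheta|,\label{volt}\\
(A_j\Gamma)'=-2\pi j(\mu,0)\,\vartheta+A_{j_1}\Gamma,\qquad
j_1=\partial_\mu j-\mu|\zeta|^{-1}\partial_{|\zeta|}j .\label{der}
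\end{gather}
The map $j\mapsto j_1$ is tame, since
$|\zeta|^{-1}\partial_{|\zeta|}j=\int_0^1\partial_{\zeta_1}^2j(\mu,\theta\zeta_1,\zeta_2)\,d\theta$.
By (\ref{radial}), the map $\vartheta\mapsto A_j\Gamma$ has order $0$ for
every smooth tame $j$. By (\ref{der}) it then has order $-1$.

Let $b\in Y$, written in the variable $\mu$. By (\ref{der}), the
equation $\cA\gamma=b$ is equivalent to
\[
2\pi j(\mu,0)\,\vartheta=A_{j_1}\Gamma-b' .
\]
Both sides are odd. By (\ref{volt}) this is a Volterra equation of the
second kind on $[0,\mu(P)]$ with bounded kernel. It has a unique odd
solution in $L^2$ supported in $[-\mu(P),\mu(P)]$, and
$\|\vartheta\|_0\le C\|b\|_1$. Since $A_{j_1}$ has order $-1$, the
solution is smooth, and for $s\ge1$
\[
\|\vartheta\|_s\le C_s\bigl(\|b\|_{s+1}+\|\vartheta\|_{s-1}+N_s\|b\|_1\bigr).
\]
Interpolation absorbs the middle term, and (\ref{radial}) gives the
claim.

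\medskip
\noindent\emph{Step III. The nonlinear map.} On $\R\times X\times Y$
define
\[
\cP(\eps,w,\gamma)=(\eps,\ w-\cG S,\ \cR S-Rk^\eps),\qquad
S=\cS\gamma,\quad U=V^\eps+\eps w .
\]
This map is smooth tame by Lemma \ref{chart} and (\ref{radial}), since
each derivative of $\cG$ or $\cR$ in $\eps$ costs one derivative in $x$.
At $\eps=0$ we have $U=V^0$ and $\cR=\cR^0$. Hence
$\cP(0,w_0,\gamma_0)=0$ for $\gamma_0=\cA^{-1}Rk$ and
$w_0=\cG\cS\gamma_0$.

It suffices to invert the derivative in $(w,\gamma)$ near this point.
Denote variations by dots. Differentiating $S=g(U)$ and $g(M)=\gamma$,
we get
\[
\dot S=\cS\tilde\gamma+\eps q\dot w,\qquad
\tilde\gamma=\dot\gamma-\frac{\gamma'}{M'}\dot M,\qquad
q=g'(U)=\cS\Bigl(\frac{\gamma'}{M'}\Bigr).
\]
The function $\gamma'/M'$ belongs to $Y$ and is smooth tame, and $\dot M$
is a tame linear function of $\dot w$. So we may use
$(\dot w,\tilde\gamma)$ as unknowns. The linearized equations
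$\dot w-\cG\dot S=h_1$, $\cR\dot S=h_2$ read
\[
\dot w=h_1+\cG\dot S,\qquad
\cA\tilde\gamma=h_2-(\cR-\cR^0)\dot S-\eps\cR^0(q\dot w).
\]
They are equivalent to the single equation $\dot S=S_0+\cK\dot S$, where
\begin{align*}
S_0&=\cS\cA^{-1}h_2+(I-\cS\cA^{-1}\cR^0)(\eps qh_1),\\
\cK&=(I-\cS\cA^{-1}\cR^0)\,q\,\eps\cG-\cS\cA^{-1}(\cR-\cR^0).
\end{align*}
We solve it among symmetric $L^2$ functions supported in
$\{U\ge M(P)\}$. By (\ref{cone}), $\cR$ and $\cR^0$ send these to even
functions supported in $[-P,P]$. By Step II and (\ref{lin}), $\cK$ has
order $-1/2$. Interpolating in the first line of (\ref{lin}), we also
get
\[
\|\cK h\|_0\le C\|\eps\cG h\|_{H^{1/2}(D)}+C\|(\cR-\cR^0)h\|_1
\le C|\eps|^{1/2}\|h\|_0 .
\]
Thus for small $\eps$ there is a unique solution, and
$\|\dot S\|_0\le2\|S_0\|_0$. It is smooth, and
\[
\|\dot S\|_s\le\|S_0\|_s+C_s\bigl(\|\dot S\|_{s-1/2}+N_s\|\dot S\|_0\bigr).
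\]
Interpolation gives a tame estimate for $\dot S$, hence for
$(\dot w,\dot\gamma)$. The inverses are continuous, by these estimates
and the identity $L^{-1}-L_0^{-1}=L^{-1}(L_0-L)L_0^{-1}$. The Nash-Moser
theorem applies, and $\cP^{-1}(\eps,0,0)$ solves (\ref{system}). \qed

\subsection{Proof of Lemma \ref{sign}}\label{sec-sign}

For $0\le p\le P$ put
\[
\Phi(p)=G(M(p))=\int_p^P\gamma\,|M'|,\qquad
\Phi^*(p)=\max_{[p,P]}|\Phi|,\qquad b=Rk^\eps .
\]

\noindent\emph{Step I. Away from the edge of the support.} At $\eps=0$
we have $M=y$, and the second equation in (\ref{system}) says that
\[
k(r)=\int_0^\infty g\bigl(y(r)-\tfrac12\tau^2\bigr)\,d\tau
=\int_{-\infty}^{y(r)}\frac{g(s)\,ds}{\sqrt{2(y(r)-s)}} .
\]
Abel's inversion formula gives $\Phi=\frac{\sqrt2}{\pi}H$ on $[0,P_0)$.
By Lemma \ref{profile}(c) and continuity in $\eps$, for each $d>0$ we
have $\Phi>0$ on $[0,P_0-d]$ when $\eps$ is small.

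\medskip
\noindent\emph{Step II. An inequality for $\Phi$.} For a Lipschitz radial
weight $j$ and $M_*\le M(0)$,
\begin{equation}\label{parts}
\int_{\R^2}g(M_*-|\zeta|^2)\,j(|\zeta|)\,d\zeta
=\pi j(0)G(M_*)+\pi\int_0^\infty G(M_*-s^2)\,j'(s)\,ds .
\end{equation}
The weight in (\ref{abel}) satisfies $|j'(s)|\le Cs$. Hence
$|\cR^0S-c\,\Phi|\le C\int_p^P\Phi^*$, where $c(p)=\pi j(\mu(p),0)$ is
bounded away from zero.

For the remainder, the solution formula for the Klein-Gordon equation on
the line gives
\[
(\cR-\cR^0)S(p)=-\frac{\eps^2}4\int_{-1}^1\iint
\tau^2\,\frac{J_1(\eps\tau\sqrt{1-\theta^2})}{\eps\tau\sqrt{1-\theta^2}}\,
S(\tau,p+\theta\eps\tau,x_2)\,d\tau\,dx_2\,d\theta .
\]
On the plane $x_1=p+\theta\eps\tau$ we have $r+|\eps\tau|\ge p$, so
$U\le M(p)$ by (\ref{cone}). Use the coordinates of Lemma \ref{chart} for
$(\theta\eps,U)$, average over rotations of $\zeta$, and apply
(\ref{parts}). This shows that for every Lipschitz function $\beta$ and
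$|\theta|\le1$,
\begin{equation}\label{plane}
\Bigl|\iint\beta(\tau,x_2)\,S(\tau,p+\theta\eps\tau,x_2)\,d\tau\,dx_2\Bigr|
\le C\|\beta\|_{W^{1,\infty}}\Phi^*(p).
\end{equation}
Since $\cR S=b$, we obtain
\begin{equation}\label{key}
|b(p)-c(p)\Phi(p)|\le C\int_p^P\Phi^*+\nu\bigl(\Phi^*(p)+|b(p)|\bigr)
\end{equation}
with $\nu=O(\eps^2)$. The term $\nu|b|$ is not needed here, but we allow
it for later use.

\medskip
\noindent\emph{Step III. Near the edge.} By (\ref{keps}),
\[
b=-m_\eps*R\sigma,\qquad
m_\eps(p)=\frac\omega2\,1_{\{|p|<T\}}\int_{|p|}^TJ_0\bigl(\sqrt{s^2-p^2}\bigr)\sin\omega s\,ds .
\]
The left derivative of $m_\eps$ at $T$ is $-\omega/2$. Take $d>0$ small,
independent of $\eps$, so that $m_\eps'\le-\frac14$ on $[T-2d,T)$ and
$\sigma\le0$ for $r\ge\rho-2d$. Let $\eps$ be so small that
$T\le\frac\pi2+d$. Then on $[P_0-d,P]$ the function $b$ is
nonincreasing, it vanishes for $p\ge P_0+d$, and
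\begin{equation}\label{blow}
b(p)\ge\frac14\int(T-p+x_1)_+\,|\sigma(x)|\,dx\ge0 .
\end{equation}
On this interval, (\ref{key}) with small $\nu$ gives
$\Phi^*\le Cb+C\int_p^P\Phi^*$. Since $b$ is monotone, Gronwall's lemma
gives $\Phi^*\le Cb$, with $C$ independent of $d$. As
$\int_p^Pb\le2d\,b(p)$, a second use of (\ref{key}) yields
\[
c(p)\Phi(p)\ge\bigl(1-C(d+\nu)\bigr)\,b(p)\ge0
\]
if $d$ and $\nu$ are small. With Step I this proves the lemma. \qed

\subsection{Proofs of the theorems}

\noindent\textbf{Proof of Theorem \ref{thm-free}.} Since $G(M(0))>0$, we
can extend $G$ to a smooth nonnegative function on $\R$ which vanishes
beyond $M(0)+1$, with derivative bounded uniformly in $\eps$. Define the
even function $F$ by $F(1+\eps^2s)=\eps^3G(s)$ on the positive half line.
Then $F'(1+\eps^2s)=\eps g(s)$ for $s\le M(0)$, and $F$ vanishes where
its argument has modulus at most $1+\eps^2M(P)$. Recall that
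$M(P)=-\log5+o(1)$.

Let $u$ be given by (\ref{ansatz}) for $|t|\le T$. On the cylinder
$\{|t|\le\eps a,\ r\le6\}$ we have $F'(u)=\eps S$. Outside it $S=0$, and
we claim that
\begin{equation}\label{outside}
|u|\le1+\eps^2(-\log6+o(1)),
\end{equation}
so that $F'(u)=0$ as well. For $r\ge6$, finite speed of propagation,
(\ref{cone}) and (\ref{match}) give $u=\psi\cos\omega t$, and
$0<\psi\le\psi(6)$. For $r\le6$ and $\eps a\le t\le T$ we have $u=v$ by
(\ref{match}), and (\ref{outside}) follows from (\ref{vbound}) and the
choice of $a$.

By (\ref{forced}), $u$ solves (\ref{eq}) for $|t|\le T$. It is even in
$t$, and near $t=T$ it equals $v$, which is odd about $T$. Since $F'$ is
odd, the rule $u(t+2T)=-u(t)$ extends $u$ to a smooth solution of period
$4T$. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{main}.} Fix a small $\eps>0$. New
constants may depend on it. The scaling $u\mapsto\alpha u$ turns $F_0'$
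into
\[
f_\alpha(u)=\alpha^{-1}F_0'(\alpha u).
\]
By (\ref{H0}), $f_\alpha$ is odd and equals $\alpha^2u^3$ times a smooth
function of $\alpha u$. We show that the construction persists for small
$\alpha$, with $f_\alpha(u)$ added to the equation.

\medskip
\noindent\emph{Step I. The tail.} Let $\mathcal H^s$ be the closed span
of the functions $\cos n\omega t$, $n$ odd, in $H^s(\R/4T\mathbb Z)$. We
look for a decaying solution $z$, with values in these spaces, of
\[
z_{tt}-\Delta z+z+f_\alpha(\psi\cos\omega t+z)=0\qquad(r\ge1).
\]
With $\tilde z=\sqrt r\,z$ and $\Omega^2=-\partial_t^2-1$, it suffices
to solve
\[
\tilde z(r)=\int_r^\infty\frac{\sin((r'-r)\Omega)}{\Omega}
\Bigl[\sqrt{r'}\,f_\alpha(\psi\cos\omega t+z)-\frac{\tilde z}{4r'^2}\Bigr]dr' .
\]
The eigenvalues of $\Omega^2$ are $-\kappa^2$ and the positive numbers
$n^2\omega^2-1$, $n\ge3$. So the kernel maps $\mathcal H^s$ to
$\mathcal H^{s+1}$ with norm at most $Ce^{\kappa(r'-r)}$. We use the norm
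$\sup_re^{2\kappa r}\|\tilde z(r)\|_{\mathcal H^1}$. The linear part of
the equation is invertible by Gronwall's lemma, because $r^{-2}$ is
integrable. The nonlinear part is a smooth map, since $f_\alpha$ is
cubic, and it vanishes at $\alpha=0$. The implicit function theorem gives
$z_\alpha$, with $z_0=0$. The gain of one derivative shows by induction
that $z_\alpha$ is smooth in $(\alpha,t,r)$, and that its derivatives are
$O(e^{-2\kappa r})$.

Let $v_\alpha=\psi\cos\omega t+\chi_3(r)z_\alpha$, where the cutoff
$\chi_3$ vanishes for $r\le1$ and equals $1$ for $r\ge2$. Then
\[
(\partial_t^2-\Delta+1)v_\alpha+f_\alpha(v_\alpha)=\eps^2\sigma\cos\omega t
\qquad(r\ge2).
\]

\noindent\emph{Step II. The nonlinearity.} For $S=\cS\gamma$ and small
$\alpha$, let $u$ be the solution on $|t|\le T$ of
\[
u_{tt}-\Delta u+u+f_\alpha(u)=-\eps S(t/\eps,x)
\]
which has the same Cauchy data as $v_\alpha$ at $t=T$. Let $u_e$ be its
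even part in $t$. In place of (\ref{system}) we consider
\begin{equation}\label{system2}
w=\eps^{-3}\bigl(u_e(\eps\tau,x)-1-\eps^2V^\eps\bigr)\ \text{ on }D,
\qquad \eps^{-2}Ru_t(0)=0 .
\end{equation}
By Duhamel's formula this is (\ref{system}) when $\alpha=0$. By
(\ref{cone}) we have $u=v_\alpha$ for $t\ge0$, $r\ge P-t$. Since
$\partial_tv_\alpha(0)=0$, it follows that $Ru_t(0)\in Y$.

By energy estimates and the product and composition inequalities, $u$ is
a smooth tame function of $(\alpha,S)$ on bounded sets. Its variation
$\dot u$ with respect to $S$ differs from the variation at $\alpha=0$ by
the solution of the free equation with source $-f_\alpha'(u)\dot u$ and
zero data at $T$. We apply the energy estimate twice. For
$\dot S\in H^s$, this difference lies in $H^{s+2}$ and its time
derivative at $t=0$ lies in $H^{s+1}$, with tame bounds of size
$O(\alpha^2)$.

In the linearized equations, $\cG$ and $\cR$ therefore change by
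operators of order $-2$ and $-3/2$, of size $O(\alpha^2)$. The operator
$\cK$ of Section \ref{sec-nm} still has order $-1/2$ and small norm on
$L^2$. The Nash-Moser theorem, now with parameter $\alpha$, gives a
solution of (\ref{system2}) depending smoothly on $\alpha$. For this
solution $u_t(0)=0$. By uniqueness $u$ is even in $t$, and so
$u=1+\eps^2U$ on $D$.

\medskip
\noindent\emph{Step III. The sign.} By continuity $\Phi>0$ on
$[0,P_0-d]$. It remains to check (\ref{key}) on $[P_0-d,P]$, with the
same function $b$.

Write $f_\alpha(u)-f_\alpha(v_\alpha)=W\,(u-v_\alpha)$, where $W$ is
smooth in $(\alpha,t,x)$ and vanishes at $\alpha=0$. Let $\Theta$ solve
\[
(\partial_t^2-\Delta+1+W)\Theta=0,\qquad
\Theta(0)=\delta(x_1-p),\quad\Theta_t(0)=0 .
\]
The progressing wave expansion \cite[Chapter VI, \S4]{ch} gives, for
$t\ge0$,
\[
\Theta=\tfrac12\delta(x_1-p-t)+\tfrac12\delta(x_1-p+t)
+\Theta_\alpha\,1_{\{|x_1-p|\le t\}},
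\]
where $\Theta_\alpha$ is smooth on the closed wedge and smooth in
$(\alpha,p)$. For $t\le T$ the wedge does not meet $\{r\le2\}$. The
function $u-v_\alpha$ has compact support in $x$, zero Cauchy data at
$T$, and zero time derivative at $0$. Green's formula gives
\[
\int_0^T\!\!\int\Theta\,\bigl(\eps S+\eps^2\sigma\cos\omega t\bigr)\,dx\,dt=0 .
\]
If $\Theta_\alpha$ is replaced by $\Theta_0$, the left side becomes
$\eps^2(\cR S-b)(p)$, by (\ref{keps}). The error is an integral over the
wedge with a weight which is $O(\alpha)$ in $C^1$.

In the term containing $S$ we set $x_1=p+\theta\eps\tau$. The Jacobian
supplies the Lipschitz factor $\tau_+$, so (\ref{plane}) bounds this term
by $C|\alpha|\Phi^*(p)$. The term containing $\sigma$ is at most
$C|\alpha|\int(T-p+x_1)_+|\sigma|\,dx$, hence at most $C|\alpha|\,b(p)$
by (\ref{blow}). So (\ref{key}) holds with $\nu$ increased by
$O(\alpha)$, and Section \ref{sec-sign} gives $G\ge0$.

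\medskip
\noindent\emph{Step IV.} Let $\tilde F$ be the function obtained from $G$
as in the proof of Theorem \ref{thm-free}. The margin in (\ref{outside})
persists for small $\alpha$. Thus $u$ solves
$u_{tt}-\Delta u+u+f_\alpha(u)+\tilde F'(u)=0$ for $|t|\le T$. It is even
in $t$ and vanishes at $T$, so it extends to a periodic solution as
before. For large $r$ it equals $v_\alpha$, and hence decays
exponentially. Finally, $\alpha u$ solves (\ref{eq}) with $F=F_0+F_1$,
where $F_1(s)=\alpha^2\tilde F(s/\alpha)$. For small $\alpha>0$, $F_1$
has the required properties. \qed

\bigskip
\noindent\textbf{Proof of Corollary \ref{cor}.} Since $F\ge0$, nonzero
data satisfy
\[
\Bigl|\operatorname{Im}\int u_t\bar u\Bigr|\le\frac12\int(|u_t|^2+|u|^2)
<\int\Bigl[\frac12\bigl(|u_t|^2+|\nabla u|^2+|u|^2\bigr)+F(|u|)\Bigr].
\]
Let $\phi(x)e^{-i\lambda t}$ be a solution with $\phi\in H^1\cap L^\infty$.
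The Pohozaev identity in the plane reads
\[
\int\bigl[(1-\lambda^2)|\phi|^2+2F(|\phi|)\bigr]=0 .
\]
If $|\lambda|<1$, this gives $\phi=0$. If $|\lambda|=1$, it gives
$F(|\phi|)=0$, hence $F'(|\phi|)=0$. Then $\phi$ is harmonic, and again
$\phi=0$. If $|\lambda|>1$, a nonzero $\phi$ would be an eigenfunction of
$-\Delta+F'(|\phi|)/|\phi|$ with positive eigenvalue. The potential is
$O(|\phi|^2)$, so it belongs to $L^{3/2}(\R^2)$, and such operators have
no positive eigenvalues \cite{kt}.

Finally, finite energy solutions of the linear equation tend to zero in
$L^2_{loc}$ as $t\to\infty$. The breather does not, so it does not
scatter. \qed

\begin{thebibliography}{99}

\bibitem{bgk} H. Berestycki, T. Gallou\"et, O. Kavian, \emph{\'Equations
de champs scalaires euclidiens non lin\'eaires dans le plan}, C. R. Acad.
Sci. Paris \textbf{297} (1983), 307--310

\bibitem{bl} H. Berestycki, P.L. Lions, \emph{Nonlinear scalar field
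equations, I}, Arch. Rational Mech. Anal. \textbf{82} (1983), 313--345

\bibitem{bmw} B. Birnir, H.P. McKean, A. Weinstein, \emph{The rigidity of
sine-Gordon breathers}, Comm. Pure Appl. Math. \textbf{47} (1994),
1043--1051

\bibitem{bcls} C. Blank, M. Chirilus-Bruckner, V. Lescarret, G.
Schneider, \emph{Breather solutions in periodic media}, Commun. Math.
Phys. \textbf{302} (2011), 815--841

\bibitem{brenner} P. Brenner, \emph{On scattering and everywhere defined
scattering operators for nonlinear Klein-Gordon equations}, J.
Differential Equations \textbf{56} (1985), 310--344

\bibitem{cd} J.R. Cannon, P. DuChateau, \emph{An inverse problem for an
unknown source term in a wave equation}, SIAM J. Appl. Math. \textbf{43}
(1983), 553--564

\bibitem{coleman} S. Coleman, \emph{Q-balls}, Nuclear Phys. B
\textbf{262} (1985), 263--283

\bibitem{ch} R. Courant, D. Hilbert, \emph{Methods of Mathematical
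Physics, Vol. II}, Interscience, New York, 1962

\bibitem{denzler} J. Denzler, \emph{Nonpersistence of breather families
for the perturbed sine Gordon equation}, Commun. Math. Phys.
\textbf{158} (1993), 397--430

\bibitem{gv} J. Ginibre, G. Velo, \emph{Time decay of finite energy
solutions of the non linear Klein-Gordon and Schr\"odinger equations},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{43} (1985), 399--442

\bibitem{ggsz} O.M.L. Gomide, M. Guardia, T.M. Seara, C. Zeng, \emph{On
small breathers of nonlinear Klein-Gordon equations via exponentially
small homoclinic splitting}, Invent. Math. \textbf{240} (2025)

\bibitem{ham} R.S. Hamilton, \emph{The inverse function theorem of Nash
and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982), 65--222

\bibitem{kt} H. Koch, D. Tataru, \emph{Carleman estimates and absence of
embedded eigenvalues}, Commun. Math. Phys. \textbf{267} (2006), 419--449

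\bibitem{ms} R. Mandel, D. Scheider, \emph{Variational methods for
breather solutions of nonlinear wave equations}, arXiv:2009.02028

\bibitem{miao} C. Miao, J. Zheng, \emph{Dynamics of nonlinear wave
equations}, arXiv:1711.01172

\bibitem{nak99} K. Nakanishi, \emph{Energy scattering for nonlinear
Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2},
J. Funct. Anal. \textbf{169} (1999), 201--225

\bibitem{nak01} K. Nakanishi, \emph{Remarks on the energy scattering for
nonlinear Klein-Gordon and Schr\"odinger equations}, Tohoku Math. J.
\textbf{53} (2001), 285--303

\bibitem{scheider} D. Scheider, \emph{Breather solutions of the cubic
Klein-Gordon equation}, arXiv:2001.04108

\bibitem{whitney} H. Whitney, \emph{Differentiable even functions}, Duke
Math. J. \textbf{10} (1943), 159--160

\end{thebibliography}
\end{document}
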